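\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{example}{Example}
\DeclareMathOperator{\gw}{gw}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\title{Solvability and Galois Width of Systems of Equations in Two Unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Ritt's theorem on inversion by radicals to rational maps in two variables. Such a map is invertible by radicals exactly when it is a composition of solvable maps that either have degree below an absolute constant or are induced by isogenies. More generally, an indecomposable rational map of the plane of large degree is induced by an isogeny unless its Galois group involves a large alternating group. Consequently, every system in two unknowns decomposes into subproblems whose degrees are bounded in terms of its Galois width. No genericity is assumed.
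\end{abstract}

\tableofcontents

\section{Introduction}

In 1922, Ritt~\cite{ritt} showed that the polynomials invertible by radicals are the compositions of linear polynomials, powers, Chebyshev polynomials and polynomials of degree at most four. For rational functions one must add the maps induced by isogenies of elliptic curves, together with further maps of bounded degree. This follows from work of Ritt, Zariski~\cite{zariski}, Guralnick--Thompson~\cite{gt} and Neubauer~\cite{neubauer}.

Applications lead instead to systems $F(x)=p$ in several unknowns. Duff~\cite{duff} measures the difficulty of such a system by its \emph{Galois width}: the least $w$ for which it can be solved by successively adjoining roots of polynomials of degree at most $w$. In practice, small width is found by decomposing the system into subproblems of low degree. Duff notes that this need not be optimal, and exhibits a subproblem of degree $36$ and width $27$. Group theory places no limit on this gap, since there are primitive groups of width $3$ and arbitrarily large degree. One would like to know whether geometry does. In a given number of unknowns, can a system be easy to solve although no decomposition shows it?

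We answer this question for two unknowns. Our main result, Theorem~\ref{thm:main}, says that \emph{an indecomposable rational map of the plane of large degree is induced by an isogeny, unless its Galois group involves a large alternating group}. The equations may have any degree, any base points, and coefficients as special as one likes. Corollary~\ref{cor:ritt} is the resulting two-variable form of Ritt's theorem. Corollary~\ref{cor:width} shows that the Galois width and the largest degree in a complete decomposition are bounded in terms of one another.

Section~\ref{sec:groups} contains the group theory. In a primitive group that involves no large alternating group, the elements with many fixed points act coordinatewise on a power of a small set. Section~\ref{sec:surfaces} contains the geometry, where the holomorphic Euler characteristic replaces the Riemann--Hurwitz formula. The difficulty is that the branch curve has unbounded degree and arbitrary singularities. We first bound its complexity linearly by the volume of the Galois closure, which lets us disregard the elements with few fixed points. We then treat the remaining elements by a variance estimate, using the independence of the coordinates. Section~\ref{sec:applications} gives the applications and examples.

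The result has two limitations. Its constants are not explicit, and we prove it only for two unknowns. For more unknowns we can offer only Conjecture~\ref{conj}.

The use of fixed point ratios goes back to the work on covers of curves by Guralnick and Thompson~\cite{gt}, continued by Frohardt--Magaard~\cite{fm} and Neftin--Zieve~\cite{nz}, among others. Burda and Khovanskii~\cite{bk} classified the univariate polynomials invertible by radicals and equations of bounded degree, in a model close to Duff's. In several variables, Esterov~\cite{esterov} characterized solvability by radicals for sparse systems with generic coefficients. Our group theory is in the spirit of~\cite{gss}, and Lemma~\ref{lem:model} adapts the boundedness method of Alexeev~\cite{alexeev} and Hacon--McKernan--Xu~\cite{hmx}. We know of no published classification of solvable rational maps in two variables.

\section{Primitive Groups}\label{sec:groups}

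\subsection{Preliminaries}

We work over $\CC$. A \emph{branched cover} $\pi:X\dashrightarrow Y$ is a dominant rational map of irreducible varieties of the same dimension, taken up to birational equivalence. We write $d$ for its degree, $\Omega$ for a generic fiber, and $G=\Gal(\pi)\le\Sym(\Omega)$ for its Galois/monodromy group. The Galois closure has a smooth projective model $Z$ on which $G$ acts, with $Y=Z/G$ and $X=Z/G_\omega$ for $\omega\in\Omega$.

The cover is \emph{indecomposable} if it is not a composition of two covers of degree greater than one. Equivalently, $G$ is primitive. In that case every nontrivial normal subgroup is transitive, and an abelian one is elementary abelian and regular.

The Galois width $\gw(\pi)=\gw(G)$ is the least $w$ such that some chain of subgroups from $G$ to $1$ has all indices at most $w$. By~\cite[\S\S2.3, 3.2]{duff}, it is the maximum of the minimal faithful permutation degrees of the composition factors. It does not increase on passing to a section (a quotient of a subgroup), and
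\begin{equation}\label{eq:width}
\gw(\pi_2\circ\pi_1)=\max(\gw(\pi_1),\gw(\pi_2)).
\end{equation}

\begin{definition}
For $m\ge5$, let $\Gamma_m$ be the class of finite groups with no section isomorphic to $A_m$.
\end{definition}

This class is closed under sections and extensions. It contains all solvable groups and all groups of width less than $m$. By the classification of finite simple groups, its nonabelian simple members have bounded order or are of Lie type and bounded rank. Throughout this section, ``bounded'' means bounded in terms of the parameters fixed in the statement at hand.

We will use Jordan's theorem in the following form~\cite[\S3.3]{dm}: a primitive group in $\Gamma_m$ with a nontrivial element moving at most $r$ points has degree bounded in terms of $m$ and $r$. For a linear map $g$ of $U$, write $[U,g]=(g-1)U$.

\begin{lemma}\label{lem:support}
Fix $m$ and $r$, and let $1\ne L\in\Gamma_m$.
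\begin{enumerate}
\item If $L$ is a transitive permutation group generated by elements moving at most $r$ points, then its degree is bounded.
\item If $L$ is an irreducible linear group on a finite $\FF_p$-space $U$, generated by elements with $|[U,g]|\le r$, then $|U|$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, choose a system of at least two blocks on which $L$ acts primitively. Some generator moves a block, so the blocks have size at most $r$. Jordan's theorem bounds their number.

For the second part, suppose first that $L$ permutes the summands of a nontrivial decomposition $U=\bigoplus U_j$. Some generator moves a summand, so $|U_j|\le r$. A generator moving $s$ summands has $|[U,g]|\ge2^{s/2}$, so the first part bounds the number of summands.

Otherwise, every normal subgroup of $L$ acts homogeneously. Thus abelian normal subgroups are cyclic, and their nontrivial elements $x$ satisfy $[U,x]=U$. We will use the inequality $|[U,[x,y]]|\le|[U,x]|^2$.

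Let $g\neq1$ be a generator, let $F$ be the Fitting subgroup of $L$, and let $E$ be the product of its components. If $g$ centralizes $FE$, then $g\in Z(FE)$ and $|U|\le r$. If not, a commutator gives $x\ne1$ in $F$ or in $E$ with $|[U,x]|\le r^2$.

Suppose $x\in F$. All characteristic abelian subgroups of $F$ are cyclic, so $F'$ is abelian by P.~Hall's theorem~\cite[Theorem 5.4.9]{gorenstein}. Either $x\in Z(F)$ or some commutator $[x,y]$ is a nontrivial element of $F'$. Hence $|U|\le r^4$.

Suppose $x\in E$. If $x\in Z(E)$ we are done. Otherwise some $x'=[x,y]$ is a noncentral element of a component $E_1$. By~\cite{gs}, a simple group of Lie type is generated by a number of conjugates of any nontrivial element that is bounded in terms of the rank. So boundedly many conjugates of $x'$ generate $E_1$. Each has a fixed space of index at most $r^4$ in $U$, and $E_1$ fixes no nonzero vector because $U$ is homogeneous for $E$. This bounds $|U|$.
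\end{proof}

\subsection{Elements with Many Fixed Points}

The \emph{fixed point ratio} $\fpr(g)$ is the proportion of points of $\Omega$ fixed by $g$.

\begin{definition}\label{def:product}
An \emph{$(a,C)$-product structure} on a primitive group $G$ is an identification $\Omega=\Lambda^t$, with $2\le|\Lambda|\le C$ and $G\le\Sym(\Lambda)\wr S_t$, such that:
\begin{enumerate}
\item $G$ is transitive on the $t$ coordinates, and $N=G\cap\Sym(\Lambda)^t$ is nontrivial;
\item on each coordinate, an element of $N$ either acts trivially or moves at least $a|\Lambda|$ points.
\end{enumerate}
\end{definition}

It will be essential that $a$ does not depend on $\varepsilon$ in the next statement.

\begin{prop}\label{prop:groups}
For each $m$ there is $a\in(0,1/2]$ with the following property. For every $\varepsilon\in(0,1)$ there is $C$ such that every primitive group $G\in\Gamma_m$ satisfies one of the following:
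\begin{enumerate}
\item[(i)] $\fpr(g)<\varepsilon$ for all $g\ne1$;
\item[(ii)] $G$ has an $(a,C)$-product structure, and $\fpr(g)<\varepsilon$ for all $g\notin N$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $G=V\rtimes H$ is affine. An element with linear part $h$ has fixed point ratio $0$ or $1/|[V,h]|$. Let $H_\varepsilon\unlhd H$ be generated by the elements with $|[V,h]|\le1/\varepsilon$. If $H_\varepsilon=1$, then (i) holds.

Otherwise, let $V=V_1\oplus\cdots\oplus V_t$ be the decomposition into homogeneous components for $H_\varepsilon$. They are permuted transitively by $H$. Each irreducible summand is nontrivial, and has bounded size by Lemma~\ref{lem:support}. A generator acting nontrivially on a summand does so on all its copies, so the multiplicities are at most $\log_2(1/\varepsilon)$. Thus $|V_i|$ is bounded. A nontrivial affine map moves at least half the points, so (ii) holds for any $a\le1/2$.

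If $G$ is not affine, the O'Nan--Scott theorem~\cite[Ch.~4]{dm} embeds it in a product action $L\wr S_{t_0}$ on $\Lambda_0^{t_0}$, with $t_0\ge1$. It is transitive on the coordinates, and its socle lies in the base group. There is a nonabelian simple group $T\in\Gamma_m$ such that one of the following holds:
\begin{itemize}
\item $L$ is primitive and almost simple with socle $T$;
\item $L$ acts on the cosets of the diagonal in $T^k$, with point stabilizer $\Aut(T)\times K$, where $K\le S_k$ is primitive and in $\Gamma_m$.
\end{itemize}
The second case, with $k=2$, includes all $G$ with a nonabelian regular minimal normal subgroup.

We claim that the largest fixed point ratio $\varphi(L)$ of a nontrivial element of $L$ tends to $0$ as $|\Lambda_0|\to\infty$. In the almost simple case, $T$ is of Lie type over $\FF_q$ with $q\to\infty$, and $\varphi(L)=O(q^{-1/2})$ by Liebeck--Saxl~\cite[Theorem 1]{ls}.

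In the diagonal case, an element with a fixed point is conjugate to some $(\alpha,\sigma)\in\Aut(T)\times K$. It fixes the coset of $(x_i)$ exactly when $\alpha(x_{\sigma(i)})=ux_i$ for all $i$ and some $u\in T$.
\begin{itemize}
\item If $\sigma=1$, the ratio is $[T:C_T(\alpha)]^{1-k}$. This tends to $0$, since the least index of a proper subgroup of $T$ grows with $|T|$.
\item If $k\ge3$ and $\sigma$ moves $s>0$ points, then $u$ and one entry in each cycle determine $(x_i)$. So the ratio is at most $|T|^{1-s/2}$. When $s<k$ we may normalize a fixed entry to $1$, which forces $u=1$ and gives $|T|^{-s/2}$. In both cases the ratio is at most $|T|^{-s/6}$, and $s\to\infty$ with $k$ by Jordan's theorem.
\item If $k=2$ and $\sigma\ne1$, the fixed points are the $y\in T$ with $\alpha(y)=y^{-1}$. If $\alpha^2\ne1$, apply the first case to the square. Otherwise each $y\alpha$ has order at most two in $T\langle\alpha\rangle\le\Aut(T)$. A positive proportion of such $y$ would give a nontrivial element with centralizer of bounded index, by Brauer--Fowler~\cite{bf}. This is impossible for large $T$.
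\end{itemize}
This proves the claim. In particular, we may choose $a=a(m)\le1/2$ with $\varphi(L)\le1-a$ for all $L$.

An element moving $s$ coordinates has fixed point ratio at most $|\Lambda_0|^{-s/2}$. Hence (i) holds unless $|\Lambda_0|$ is bounded. In that case, consider the group induced by $G$ on the coordinates, and its normal subgroup generated by the elements moving at most $2\log_2(1/\varepsilon)$ of them. The orbits of this subgroup have bounded size by Lemma~\ref{lem:support}. Merging each orbit into a single coordinate gives (ii).
\end{proof}

\section{Covers of Surfaces}\label{sec:surfaces}

\subsection{Volumes and Euler Characteristics}

From now on, constants implied by $O(\cdot)$ are absolute. We write $K$ for a canonical divisor, and $D\preceq D'$ when $D'-D$ is pseudo-effective. The volume $\vol(Z)$ of a surface of general type is $K^2$ on its minimal model. We use the following results.

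\begin{enumerate}
\item[\textbf{S1}] There are absolute constants $\delta>0$ and $M$ as follows. Let $G$ act faithfully on a smooth surface $Z$ of general type, and let $K+\Delta$ be the divisor on $Z/G$ that pulls back to $K_Z$. Then $\vol(Z)/|G|\ge\delta$, and $M(K+\Delta)$ defines a birational map~\cite[Theorem 1.4]{hmx}.
\item[\textbf{S2}] A surface of general type satisfies $\chi(\OO_Z)\ge\vol(Z)/9$. This is the Bogomolov--Miyaoka--Yau inequality~\cite[Ch.~VII]{bhpv}.
\item[\textbf{S3}] The minimal model program (MMP) holds for klt surface pairs, also equivariantly. Each $(K+\Delta)$-negative extremal ray contains a curve of $(K+\Delta)$-degree at least $-4$. Cartier divisors trivial on the ray descend to its contraction~\cite{km,prokhorov}.
\item[\textbf{S4}] On a normal surface, with Mumford's intersection pairing, a prime divisor $E$ of geometric genus $g$ satisfies $(K+E)\cdot E\ge2g-2$; see~\cite{sakai}.
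\item[\textbf{S5}] Three or more disjoint, numerically proportional irreducible curves on a smooth projective surface are the supports of fibers of a single fibration~\cite[Theorem 2.1]{totaro}.
\end{enumerate}

For a simple normal crossing (SNC) curve $B=\sum B_i$ on a smooth projective surface $Y$, define
\[
\kappa(Y,B)=\sum_i\big(|K\cdot B_i|+|B_i^2|\big)+\#\{\text{nodes of }B\}.
\]

\begin{lemma}\label{lem:model}
Let $G$ act faithfully on a surface $Z$ of general type with rational quotient, and put $\nu=\vol(Z)/|G|$. Then $Z/G$ has a smooth projective model $Y$, with an SNC curve $B$ containing the branch locus, such that $\kappa(Y,B)=O(\nu)$.
\end{lemma}

\begin{proof}
Take a resolution $Y^*\to Z/G$ on which the branch curve $B^*$ is SNC. Put $\Delta^*=\sum(1-1/e_i)B_i^*$, where the $e_i$ are the ramification indices. Then $\vol(K+\Delta^*)=\nu\ge\delta$. By \textbf{S1}, after further blow-ups there is a base-point-free big divisor $A\preceq M(K+\Delta^*)$. We may also assume that the components of $B^*$ of positive $A$-degree are pairwise disjoint. Let $B'$ be their sum.

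Call $D$ \emph{controlled} if $D\preceq O(1)(K+\Delta^*)$. By Kawamata--Viehweg vanishing and Riemann--Roch, $K+jA$ has a section for some $j\in\{1,2,3\}$. So $-K\preceq3A$. It follows that $A$, $\pm K$, $\Delta^*$ and $B^*\le2\Delta^*$ are controlled. We claim that
\begin{equation}\label{eq:control}
L\cdot D\le O(\nu)\qquad\text{if $L$ and $D$ are controlled and $L$ is nef and integral.}
\end{equation}
Indeed, by \textbf{S3} the MMP for $K+\Delta^*+5L$ contracts only curves of $L$-degree zero. If $P$ is the nef part of this divisor, then $5L\preceq P$, and so
\[
L\cdot(K+\Delta^*)\le L\cdot P\le P^2/5=O(\nu).
\]

Now repeatedly contract $(-1)$-curves $E$ with $A\cdot E=0$ and $B'\cdot E\le1$, until none remain. On the resulting smooth surface $Y_1$, the curve $B'$ is still smooth. The divisor $L=2K+B'+10A$ is nef there: by \textbf{S3}, a negative extremal ray would have $A$-degree zero, and so would give another such $E$. The pullback of $L$ to $Y^*$ is controlled. Write the image of $B^*$ as $B_1=B'+B''$. By~\eqref{eq:control}, the numbers $L\cdot B_1$, $A\cdot B_1$, $|K\cdot L|$ and $|K\cdot A|$ are $O(\nu)$.

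A component $E$ of $B'$, of genus $g$, satisfies
\[
A\cdot E\ge1,\qquad K\cdot E+2g\le L\cdot E,\qquad K\cdot E\ge-3A\cdot E.
\]
The second inequality is adjunction. For the third, either $E$ is nef or $K\cdot E\ge-1$. Hence $\sum(1+g+|K\cdot E|)=O(\nu)$ over these components. Then $2K^2=K\cdot(L-B'-10A)=O(\nu)$, so the rational surface $Y_1$ has Picard number $10-K^2=O(\nu)$.

The components $E$ of $B''$ are contracted by $A$. They span a negative definite lattice, so there are $O(\nu)$ of them. They satisfy $K\cdot E\ge-1$ and $L\cdot E=2K\cdot E+B'\cdot E$. Thus $\sum|K\cdot E|$ and $B'\cdot B''$ are $O(\nu)$. Since $(B'')^2\le0$, adjunction shows that their arithmetic genera and pairwise intersection numbers also sum to $O(\nu)$. In particular, the total delta invariant of $B_1$ is $O(\nu)$.

Finally, let $(Y,B)$ be the minimal embedded resolution of $B_1$, with its reduced total transform. Consider the multiplicities $\mu$ of the strict transform at the points blown up. Those with $\mu\ge2$ sum to at most twice the delta invariant. Each branch then needs at most as many further blow-ups as its original multiplicity. So $\sum\mu=O(\nu)$. Each blow-up increases $\sum|K\cdot B_i|$ by at most $\mu+3$, and there are $O(\nu)$ nodes at the end. The formula $B_i^2=2g_i-2-K\cdot B_i$ completes the proof.
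\end{proof}

Fix an SNC pair $(Y,B)$ and a homomorphism $\pi_1(Y\setminus B)\to G$. A finite $G$-set $\Omega$ determines a normal finite cover $X_\Omega\to Y$. Put $\chi(\Omega)=\chi(\OO_{X_\Omega})/|\Omega|$. The cover has only quotient singularities, so $\chi(\OO_{X_\Omega})$ can be computed on any smooth model.

\begin{lemma}\label{lem:stability}
There is a universal function $\eta(\varepsilon)$, tending to $0$ with $\varepsilon$, as follows. If the fixed point ratios of each $g\in G$ on $\Omega$ and on $\Omega'$ differ by at most $\varepsilon$, then
\[
|\chi(\Omega)-\chi(\Omega')|\le\eta(\varepsilon)\,\kappa(Y,B).
\]
\end{lemma}

\begin{proof}
The pushforward of $\OO_{X_\Omega}$ is a vector bundle with a logarithmic connection whose residues have eigenvalues in $[0,1)$. Let $\alpha_i$ be a uniformly random eigenvalue of the residue along $B_i$. At a node of $B_i$ and $B_j$ the two residues commute, so $(\alpha_i,\alpha_j)$ has a joint distribution. The residue formula for Chern classes (\cite{ohtsuki}, \cite[Appendix B]{ev}) and Riemann--Roch give
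\[
\chi(\Omega)=\chi(\OO_Y)+\frac12\sum_i\big(\EE[\alpha_i]\,K\cdot B_i+\EE[\alpha_i^2]\,B_i^2\big)+\sum_{\text{nodes}}\EE[\alpha_i\alpha_j].
\]
It suffices to show that each expectation changes by $o(1)$ as $\varepsilon\to0$, uniformly in all the data.

View these distributions on $\RR/\ZZ$ and $(\RR/\ZZ)^2$. Their Fourier coefficients are fixed point ratios of elements of the local monodromy groups. Decomposing $\Omega$ into orbits shows that they are mixtures of uniform measures on finite subgroups. In particular, the probability that $\alpha_i$ is nonzero and within $\beta$ of an integer is at most $2\beta$.

Let $\psi:\RR/\ZZ\to[0,1)$ be the fractional part. Let $\psi_n$ be its $n$th Fej\'er mean, redefined to be $0$ at the origin. Then $0\le\psi_n\le1$, and $\psi_n\to\psi$ uniformly outside any punctured neighborhood of the origin. So $\EE|\psi(\alpha_i)-\psi_n(\alpha_i)|\to0$ uniformly in $\Omega$.

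The indicator function of the origin is the pointwise limit of $J^{-1}\sum_{k<J}e^{2\pi\sqrt{-1}k\alpha}$. Hence $\psi_n$ is a pointwise limit of trigonometric polynomials whose coefficients have absolute sum at most some $C_n\ge1$. With $\psi_n$ in place of $\psi$, the expectations for $\Omega$ and $\Omega'$ therefore differ by at most $C_n^2\varepsilon$. Let $n\to\infty$ slowly as $\varepsilon\to0$.
\end{proof}

\subsection{Product Actions}

Lemma~\ref{lem:stability} will let us replace $X=Z/G_\omega$ by $Z/N_\omega$. We now show that the latter retains a fixed proportion of the volume of $Z$.

\begin{prop}\label{prop:product}
For each $a\in(0,1/2]$ there is $c(a)>0$ with the following property. Let a primitive group $G$ with an $(a,C)$-product structure act faithfully on a surface $Z$ of general type. If $t$ is sufficiently large in terms of $a$ and $C$, then $Z/N_\omega$ is of general type and
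\[
\vol(Z/N_\omega)\ge c(a)\,\vol(Z)/|N_\omega|.
\]
\end{prop}

\begin{proof}
Let $k_0$ be a large integer depending only on $a$, to be chosen in Step 4. Put $Q=G/N$. Choose a smooth projective $Q$-equivariant model $W^*$ of $Z/N$ on which the branch curve $S=\sum S_j$ of $Z\dashrightarrow Z/N$ is SNC. We use the same letters for the images of $S$ and $S_j$ on lower models.

We will run the $Q$-equivariant MMP on $W^*$ with boundaries supported on $S$ and coefficients at most $1/6$. The resulting surfaces have Du Val singularities. Indeed, all exceptional divisors keep log discrepancy at least $5/6$. On the minimal resolution of a klt singularity, by contrast, a curve of self-intersection at most $-3$ has log discrepancy at most $2/3$.

\medskip\noindent\emph{Step 1: the branch curve is large.}
A subgroup of $\Sym(\Lambda)^t$ with $r$ generators has order bounded in terms of $r$ and $C$, since its coordinates realize only boundedly many different homomorphisms. A nontrivial normal subgroup of $G$ has order at least $2^t$. So, for fixed $r$ and large $t$:
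\begin{quote}
$(\dagger)$ No equivariant model of $Z/N$ has a $Q$-invariant fibration whose general fiber has genus at most one and meets $S$ in at most $r$ points.
\end{quote}
To see this, note that the monodromy group over such a fiber has at most $r+2$ generators. It is the kernel of the action of $N$ on the base of the Stein factorization of the induced fibration of $Z$. Hence it is normal in $G$, and therefore trivial. But then $Z$ is covered by curves of genus at most one, which is impossible.

Put $\beta=a/(24k_0)$. We claim that $K+\beta S$ is pseudo-effective on $W^*$. If not, its MMP ends in a Mori fiber space. Over a curve, the general fiber is rational and meets $S$ in fewer than $2/\beta$ points, contradicting $(\dagger)$. Over a point, we have a Du Val del Pezzo surface. A general member of the very ample system $|-4K|$ has genus at most $55$ and meets $S$ in fewer than $36/\beta$ points. Its preimage in $Z$ is irreducible by Bertini's theorem. So $N$ has boundedly many generators, again a contradiction.

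\medskip\noindent\emph{Step 2: a minimal model.}
Let $k_j\ge1$ be the number of coordinates on which an inertia group over $S_j$ acts nontrivially. Define
\[
\theta^*=\sum_js_j^*S_j,\qquad s_j^*=\tfrac16\min(1,k_j/k_0).
\]
By Step 1, $K+\gamma\theta^*$ is pseudo-effective for all $\gamma\ge a/4$. Step 1 also gives $K+\theta^*\succeq(K+S)/(12k_0)$. Therefore
\begin{equation}\label{eq:v}
v:=\vol(K+\theta^*)\ge\frac{\vol(Z)}{144k_0^2\,|N|}.
\end{equation}
By \textbf{S1}, $\vol(Z)/|N|\ge\delta|Q|\ge\delta t$. So we may assume $v\ge1$.

Run the MMP for $K+\theta^*$, and let $W$ be the minimal resolution of the resulting Du Val surface. The log canonical divisor pulls back to a nef divisor
\[
P=K+\theta,\qquad\theta=\sum_js_jS_j,\qquad P^2=v.
\]
Here $0\le s_j\le s_j^*$. Equality $s_j=s_j^*$ holds unless $S_j$ is \emph{exceptional}, meaning that it is one of the $(-2)$-curves of the resolution. In that case $P\cdot S_j=0$.

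Both $K$ and $\theta$ are pullbacks from the Du Val surface. So $K+\gamma\theta$ remains pseudo-effective for $\gamma\ge a/4$. A divisor exceptional over $W$ has log discrepancy at least $5/6$ for $(W,\theta)$, and at least $2$ for $(W,0)$. Hence $(W,\theta/2)$ is canonical.

\medskip\noindent\emph{Step 3: numerical bounds on $W$.}
Let $r_j=1$ if $S_j$ has geometric genus zero, and $r_j=0$ otherwise. Write $\rho$ for the Picard number of $W$. We claim that
\begin{equation}\label{eq:bounds}
\rho,\qquad\sum_js_j|K\cdot S_j|,\qquad\sum_js_jr_j,\qquad\sum_{j\ne j'}s_js_{j'}\,S_j\cdot S_{j'}\qquad\text{are all }O(v).
\end{equation}

Since $K+\theta/2$ is pseudo-effective, $P\cdot\theta\le2v$ and $|K\cdot P|\le v$. Adjunction gives $P\cdot S_j\ge(1-s_j)K\cdot S_j-2s_j$. So $K\cdot S_j\le2P\cdot S_j$ whenever $K\cdot S_j\ge1$. The positive terms of $K\cdot\theta=\sum s_jK\cdot S_j$ therefore sum to at most $4v$, and $K^2=K\cdot P-K\cdot\theta\ge-5v$. The Hodge index theorem gives $K^2\le v$, so $K\cdot\theta\ge-2v$. This proves the second bound, and also $\theta^2=P\cdot\theta-K\cdot\theta\le4v$.

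Next we show that $p_g(W)=O(v)$. Assume $p_g\ge2$, and let $D\preceq P$ be the mobile part of $|K|$. If $D^2>0$, then $p_g\le D^2+2\le v+2$. Otherwise $D$ is a sum of at least $p_g-1$ fibers $F$ of a $Q$-invariant fibration, and it suffices to show that $P\cdot F\ge1$. This is clear unless $K\cdot F=0$. In that case $F$ has genus one, and the fixed part of $|K|$ is vertical. Horizontal curves then have positive $K$-degree, so they are not exceptional. Applying $(\dagger)$ with $r=6k_0$ gives $\theta\cdot F\ge1$.

Noether's formula now bounds the topological Euler number and the Picard number:
\[
e(W)\le12+12p_g-K^2=O(v),\qquad\rho\le10+10p_g-K^2=O(v).
\]

For the third bound, we need only consider the $S_j$ with $r_j=1$ and $K\cdot S_j=0$. Consider a pairwise disjoint family of such curves, each of self-intersection $-2$ or $0$. At most $\rho$ of them are $(-2)$-curves. The others are singular, and numerically proportional by the Hodge index theorem. If there are three or more, \textbf{S5} makes them singular fibers of a genus one fibration, so there are at most $e(W)$. Thus the family has at most $C_1v$ members, for an absolute constant $C_1\ge1$.

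Put $\gamma_1=(2C_1)^{-1/2}$. The curves with $P\cdot S_j\ge\gamma_1$ contribute at most $2v/\gamma_1$ to $\sum s_jr_j$. Suppose $n$ curves remain. By the Hodge index theorem, each has self-intersection $-2$ or $0$, and their sum has self-intersection at most $n^2\gamma_1^2/v$. So at most $n+n^2\gamma_1^2/(2v)$ pairs of them meet. Tur\'an's theorem gives a disjoint subfamily of size at least $n/(3+n\gamma_1^2/v)$. This is at most $C_1v$, whence $n\le6C_1v$.

The last bound in~\eqref{eq:bounds} follows from $\theta^2\le4v$ and $-S_j^2\le|K\cdot S_j|+2r_j$.

\medskip\noindent\emph{Step 4: a divisor of small variance.}
Let $f:Z'\to W$ be the normalization of $W$ in $\CC(Z)$. We divide intersection numbers on $Z'$ by $|N|$, so that $f^*$ preserves them. For a prime divisor $D$ on any finite cover of $W$, let $\hat D$ be $D$ multiplied by its ramification index. Put
\[
\lambda_j=s_j/k_j\le1/(6k_0).
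\]
For a coordinate $i$ and a point $x\in\Lambda$, define $R_{i,x}=\sum\lambda_j\hat D$. The sum runs over all $j$ and all primes $D\subset Z'$ above $S_j$ whose inertia group moves $x$ in the $i$th coordinate. For $\omega\in\Lambda^t$, put
\[
\theta_\omega=\sum_iR_{i,\omega_i}\le f^*\theta.
\]
This divisor is $N_\omega$-invariant. It contains $D$ only if the inertia group of $D$ moves $\omega$.

The average of $R_{i,x}$ over $x$ is the pullback of a divisor $\bar R_i$ on $W$. By Definition~\ref{def:product}, $\bar\theta=\sum_i\bar R_i$ satisfies $a\theta\le\bar\theta\le\theta$. Write $\theta_\omega=f^*\bar\theta+u_\omega$.

The group $N$ is transitive on $\Lambda^t$, hence on each coordinate. So $u_\omega$ and $R_{i,x}-f^*\bar R_i$ are orthogonal to all pullbacks from $W$, and their squares do not depend on $\omega$ or $x$. Average $u_\omega^2$ over $\omega$. The coordinates $\omega_i$ are independent, so the cross terms vanish:
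\begin{equation}\label{eq:variance}
-u_\omega^2=\sum_i\bar R_i^2-\sum_iR_{i,x}^2.
\end{equation}
Since $Q$ preserves $P$ and permutes the $\bar R_i$ transitively, $\bar R_i\cdot P\le2v/t$. By the Hodge index theorem, the first sum in~\eqref{eq:variance} is at most $4v/t$.

For the second sum, let $g:X_i\to W$ be the quotient of $Z'$ by the stabilizer in $N$ of $x$ in the $i$th coordinate. It has degree $|\Lambda|$. The divisor $R_{i,x}$ is the pullback of $R=\sum\lambda_j\hat E$, summed over the ramified primes $E\subset X_i$, with $j$ determined by $g(E)=S_j$. For one such $E$, the ramification formula and \textbf{S4} give
\[
\Big(g^*K+\sum_{E'\text{ ramified}}\hat E'\Big)\cdot E\ge(K_{X_i}+E)\cdot E\ge-2r_j.
\]
Distinct curves intersect nonnegatively. Comparing the coefficients of $R$ with $\lambda_j$, we obtain
\[
R\cdot E\ge-\lambda_jb_j\deg(E/S_j),\qquad b_j=|K\cdot S_j|+2r_j+\sum_{j':\,\lambda_{j'}<\lambda_j}S_j\cdot S_{j'}.
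\]
Multiply by the coefficient of $E$ in $R$, sum over $E$, and divide by $|\Lambda|$. Each $S_j$ is a branch curve of exactly $k_j$ of the covers $X_i$, so
\[
-\sum_iR_{i,x}^2\le\sum_jk_j\lambda_j^2b_j=\sum_js_j\lambda_jb_j.
\]

By~\eqref{eq:bounds}, the terms $|K\cdot S_j|+2r_j$ contribute $O(v)/k_0$ to this sum. Now consider a pair with $\lambda_{j'}<\lambda_j$. If $S_{j'}$ is not exceptional, then $k_{j'}>k_0$. Hence $s_{j'}=1/6$ and $\lambda_j\le s_{j'}/k_0$. These pairs contribute $O(v)/k_0$ by~\eqref{eq:bounds}. If $S_{j'}$ is exceptional, then $\sum_{j\ne j'}s_jS_j\cdot S_{j'}=2s_{j'}\le1$, and there are at most $\rho$ such curves. These pairs also contribute $O(v)/k_0$.

Altogether $-u_\omega^2\le(4/t+O(1)/k_0)\,v$. Choosing $k_0$ in terms of $a$ alone, and taking $t$ large, we get
\[
-u_\omega^2\le a^2v/8.
\]

\medskip\noindent\emph{Step 5: conclusion.}
By Step 2, $K+\bar\theta/2\succeq K+a\theta/2\succeq(a/4)P$. Therefore
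\[
f^*K+\theta_\omega/2\ \succeq\ (a/4)f^*P+u_\omega/2.
\]
The right side has square at least $a^2v/32$ and positive intersection with $f^*P$. By Riemann--Roch on a resolution, it is big with volume at least its square. The left side thus descends to a divisor on $Z'/N_\omega$ of volume at least $|\Omega|\,a^2v/32$.

It remains to compare this divisor with the canonical divisor of a resolution $\hat X$ of $Z'/N_\omega$. A prime divisor of $\hat X$ restricts to $\ell$ times a divisorial valuation $w$ of $W$. Its coefficient in $K_{\hat X/W}$ is $\ell A(w)-1$, where $A(w)$ is the log discrepancy for $(W,0)$. Its coefficient in the pullback of $\theta_\omega/2$ is at most $\ell w(\theta)/2$.

If $w$ is exceptional over $W$, the first coefficient is at least the second, because $(W,\theta/2)$ is canonical. If not, the first coefficient is $\ell-1$. The second is zero when $\ell=1$, and at most $\ell/12$ otherwise. Hence $\vol(\hat X)\ge|\Omega|\,a^2v/32$. Since $|\Omega|=|N|/|N_\omega|$, inequality~\eqref{eq:v} completes the proof.
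\end{proof}

\subsection{The Structure Theorem}

We first combine the preceding results into a lower bound that is linear in the degree. It plays the role of the genus bounds for covers of curves in~\cite{gt,neubauer}.

\begin{theorem}\label{thm:chi}
For each $m$ there are $c>0$ and $d_0$ as follows. Let $\pi:X\dashrightarrow Y$ be an indecomposable cover of degree $d\ge d_0$, with $X$ smooth and projective, $Y$ a rational surface, and $G=\Gal(\pi)\in\Gamma_m$. If the Galois closure $Z$ is of general type, then
\[
\chi(\OO_X)\ge c\,d\,\frac{\vol(Z)}{|G|}\ge c\,\delta\,d.
\]
\end{theorem}

\begin{proof}
Take $a$ from Proposition~\ref{prop:groups}, and put $c_1=\min(1,c(a))$. Let $\nu=\vol(Z)/|G|$, and choose $(Y,B)$ as in Lemma~\ref{lem:model}. We can fix $\varepsilon$, depending only on $m$, so that $\eta(\varepsilon)\kappa(Y,B)\le c_1\nu/18$.

Apply Proposition~\ref{prop:groups} with this $\varepsilon$. In case (i), put $N=1$. In case (ii), we have $t\ge\log d/\log C$, so Proposition~\ref{prop:product} applies when $d$ is large. In both cases $\vol(Z/N_\omega)\ge c_1\vol(Z)/|N_\omega|$. By \textbf{S2}, the $G$-set $\Omega'=G/N_\omega$ satisfies $\chi(\Omega')\ge c_1\nu/9$.

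The set $\Omega'$ is regular in case (i), and is isomorphic to $\Omega\times G/N$ in case (ii). So elements of $N$ have the same fixed point ratio on $\Omega$ and $\Omega'$. All other elements have ratio less than $\varepsilon$ on $\Omega$ and zero on $\Omega'$. Lemma~\ref{lem:stability} gives $\chi(\Omega)\ge c_1\nu/18$. The last inequality of the theorem is \textbf{S1}.
\end{proof}

We now define the covers that generalize power, Chebyshev and Latt\`es maps.

\begin{definition}
Let $k$ be $\CC$ or the function field of a complex curve. Let $A$ be a torsor under a semi-abelian variety over $k$, with $\dim_kA+\operatorname{trdeg}_{\CC}k\le2$. Let $G=V\rtimes H$ be a finite group of affine automorphisms of $A$, possibly acting nontrivially on $k$, such that $V$ acts by translations. The isogeny $A\to A/V$ induces a cover
\[
A/H\longrightarrow(A/V)/H.
\]
A cover is of \emph{isogeny type} if it has this form, or is obtained from one of this form by a base change preserving the Galois group.
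\end{definition}

An indecomposable cover of isogeny type has $V\cong\FF_p^r$ for a prime $p$, with $r\le2\dim_kA\le4$. Its degree is therefore $p^r\le\gw(\pi)^4$.

\begin{theorem}\label{thm:main}
For each $m$ there is $D(m)$ such that every indecomposable cover of rational surfaces, of degree greater than $D(m)$ and with Galois group in $\Gamma_m$, is of isogeny type.
\end{theorem}

\begin{proof}
Let $d$ be large and put $H=G_\omega$. A rational surface has $\chi(\OO)=1$, so Theorem~\ref{thm:chi} shows that $Z$ is not of general type. To obtain isogeny type, it suffices to find an affine action of $G$ in which a nontrivial normal subgroup acts by translations. That subgroup is then regular on $\Omega$, and $H$ is a complement.

Replace $Z$ by an output of the $G$-equivariant MMP. By the Enriques classification, one of the following holds: $Z$ is a K3 or Enriques surface; $Z$ is abelian; $Z$ is del Pezzo of invariant Picard number one; or $Z$ has an invariant fibration with fibers of genus at most one.

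Finite automorphism groups of K3 surfaces embed in $\mathrm{GL}_{22}(\ZZ)$. They have bounded order, and so do those of Enriques surfaces. This excludes the first case. If $Z$ is abelian, $G$ acts affinely and its translations form a subgroup of bounded index, so we are done.

Suppose $Z$ is del Pezzo. Since $G$ is large, $Z$ is $\PP^2$, $\PP^1\times\PP^1$, or the del Pezzo surface of degree six. By the classification of their finite automorphism groups~\cite{di}, there are two possibilities. Either $G$ preserves a dense torus, in which case its translations have index at most $12$ and we are done, or $G$ fixes a point of $\PP^2$. Blowing up that point gives an invariant ruling.

It remains to treat an invariant fibration $Z\to T$ with fibers of genus at most one. Let $G_0$ be the kernel of the action on $T$. If $G_0\ne1$, then $|G_0|\ge d$, and $G_0$ acts faithfully on the generic fiber over $k=\CC(T)$. In genus one, its translations have index at most six and are normal in $G$. In genus zero, $G_0$ is cyclic or dihedral. Its cyclic subgroup of index at most two is normal in $G$ and fixes two geometric points. Their complement is a $G$-invariant torsor under a one-dimensional torus, on which this subgroup acts by translations. In both cases $\pi$ is of isogeny type.

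If $G_0=1$, then $\pi$ is a base change of the cover of rational curves $T/H\to T/G$. We claim that $T$ has genus at most one. This is clear if $H=1$. Otherwise $G\wr S_2\in\Gamma_m$ is primitive on $\Omega^2$~\cite[Lemma 2.7A]{dm}. It is the Galois group of
\[
\PP^2=\Sym^2(T/H)\longrightarrow\Sym^2(T/G)=\PP^2,
\]
whose Galois closure is $T\times T$. By Theorem~\ref{thm:chi}, this surface is not of general type, which proves the claim. The argument of the preceding paragraph now applies to the curve $T$, with $k=\CC$.
\end{proof}

\section{Applications}\label{sec:applications}

A system $F_1(x_1,x_2)=p_1$, $F_2(x_1,x_2)=p_2$, with algebraically independent rational functions $F_1,F_2$, is a branched cover $\pi:\CC^2\dashrightarrow\CC^2$. A \emph{complete decomposition} writes $\pi$ as a composition of indecomposable covers. All intermediate surfaces are rational by Castelnuovo's theorem, and the Galois group of each factor is a section of $\Gal(\pi)$. So Theorem~\ref{thm:main} applies factor by factor.

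\subsection{Solving by Radicals}

\begin{cor}\label{cor:ritt}
There is an absolute constant $D$ such that a system in two unknowns is solvable by radicals if and only if it is a composition of covers with solvable Galois groups, each of degree at most $D$ or of isogeny type.

More generally, suppose a system is solvable by radicals and equations of degree at most $k$. Then every factor in a complete decomposition is of isogeny type or has degree bounded in terms of $k$.
\end{cor}

\begin{proof}
In the second statement, every nonabelian composition factor of $\Gal(\pi)$ has width at most $k$. So $\Gal(\pi)\in\Gamma_m$ for $m=\max(5,k+1)$, and Theorem~\ref{thm:main} applies. This also gives one direction of the first statement, with $D=D(5)$. For the other, invert the factors one at a time.
\end{proof}

Theorem~\ref{thm:chi} also constrains solvable maps from irrational surfaces, whose existence is raised in~\cite{bp}.

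\begin{cor}
Let $X$ be a smooth projective surface of general type. Every indecomposable cover $X\dashrightarrow\PP^2$ with solvable Galois group has degree $O(\chi(\OO_X))$.
\end{cor}

\begin{proof}
The Galois closure dominates $X$, so it is of general type. Apply Theorem~\ref{thm:chi} with $m=5$, using $\chi(\OO_X)\ge1$.
\end{proof}

The next example shows that isogenies over function fields cannot be left out of Theorem~\ref{thm:main}.

\begin{example}
The pencil of elliptic curves $y^2=x^3+x+s$ fills the $(x,y)$-plane. Multiplication by a prime $p$ on each member defines a rational map $\CC^2\dashrightarrow\CC^2$ of degree $p^2$. The two nodal members have vanishing cycles that meet once, so the pencil has monodromy $\mathrm{SL}_2(\ZZ)$. The map therefore has the primitive Galois group $\FF_p^2\rtimes\mathrm{SL}_2(\FF_p)$, which lies in $\Gamma_6$.

In particular, $\mathrm{PSL}_2(\FF_p)$ occurs as a composition factor for every $p\ge5$. In one variable, only finitely many nonabelian simple groups other than the alternating groups can occur~\cite{fm}.
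\end{example}

\subsection{Width and Decomposition}

\begin{cor}\label{cor:width}
There is a function $\Phi$ as follows. Let $\pi$ be a system in two unknowns, and let $d_{\max}$ be the largest degree of a factor in any given complete decomposition. Then
\[
\gw(\pi)\le d_{\max}\le\Phi(\gw(\pi)).
\]
\end{cor}

\begin{proof}
The first inequality follows from~\eqref{eq:width}. Put $w=\gw(\pi)$ and $m=\max(5,w+1)$. Each factor has width at most $w$, so its group lies in $\Gamma_m$. By Theorem~\ref{thm:main}, its degree is at most $\max(D(m),w^4)$.
\end{proof}

Thus a family of systems in two unknowns has bounded Galois width exactly when its members decompose into subproblems of bounded degree. The exponent $4$ for isogeny type is attained.

\begin{example}
Let $E=\CC/\ZZ[i]$, and let $p\equiv3\pmod4$ be prime. The group $H=(\ZZ/4)\wr S_2$ acts on $E\times E$ with quotient $\PP^2$. Multiplication by $p$ induces an endomorphism of $\PP^2$ with Galois group $\FF_p^4\rtimes H$. Each factor $\ZZ/4$ is irreducible on the $p$-torsion of its copy of $E$, so $H$ is irreducible on $\FF_p^4$. The map is therefore indecomposable, of degree $p^4$ and width $p$.
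\end{example}

\subsection{More Unknowns}

Any extension of Corollary~\ref{cor:width} must have constants that grow with the number of unknowns.

\begin{example}
Let $n$ be a power of two, and apply a generic quartic polynomial to each coordinate of $\CC^n$. This map descends to the quotient by cyclic shifts of the coordinates, which is a rational variety. The resulting system in $n$ unknowns has Galois group $S_4\wr\ZZ/n$. It is indecomposable, of degree $4^n$ and width $3$.
\end{example}

We expect this dependence to be the only obstruction.

\begin{conjecture}\label{conj}
An indecomposable cover $\CC^n\dashrightarrow\CC^n$ has degree bounded in terms of $n$ and its Galois width.
\end{conjecture}

Corollary~\ref{cor:width} proves the case $n=2$. Our argument does not extend directly. It relies on the positivity of $\chi(\OO)$ for surfaces of general type, which fails for threefolds, and on the resolution of linear size in Lemma~\ref{lem:model}.

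\begin{thebibliography}{99}
\bibitem{alexeev} V.~Alexeev. Boundedness and $K^2$ for log surfaces. \emph{Internat. J. Math.} 5 (1994), 779--810.
\bibitem{bhpv} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven. \emph{Compact Complex Surfaces}. 2nd ed., Springer, 2004.
\bibitem{bf} R.~Brauer and K.~Fowler. On groups of even order. \emph{Ann. of Math.} 62 (1955), 565--583.
\bibitem{bp} S.~Brivio and G.~P.~Pirola. Alternating groups and rational functions on surfaces. arXiv:math/0401107.
\bibitem{bk} Y.~Burda and A.~Khovanskii. Polynomials invertible in $k$-radicals. \emph{Arnold Math. J.} 2 (2016), 121--138.
\bibitem{dm} J.~Dixon and B.~Mortimer. \emph{Permutation Groups}. Springer, 1996.
\bibitem{di} I.~Dolgachev and V.~Iskovskikh. Finite subgroups of the plane Cremona group. In \emph{Algebra, Arithmetic, and Geometry}, vol.~I, Birkh\"auser, 2009, 443--548.
\bibitem{duff} T.~Duff. A Galois-theoretic complexity measure for solving systems of algebraic equations. arXiv:2503.17884.
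\bibitem{ev} H.~Esnault and E.~Viehweg. Logarithmic de Rham complexes and vanishing theorems. \emph{Invent. Math.} 86 (1986), 161--194.
\bibitem{esterov} A.~Esterov. Galois theory for general systems of polynomial equations. \emph{Compos. Math.} 155 (2019), 229--245.
\bibitem{fm} D.~Frohardt and K.~Magaard. Composition factors of monodromy groups. \emph{Ann. of Math.} 154 (2001), 327--345.
\bibitem{gss} D.~Gluck, \'A.~Seress and A.~Shalev. Bases for primitive permutation groups and a conjecture of Babai. \emph{J. Algebra} 199 (1998), 367--378.
\bibitem{gorenstein} D.~Gorenstein. \emph{Finite Groups}. 2nd ed., Chelsea, 1980.
\bibitem{gs} R.~Guralnick and J.~Saxl. Generation of finite almost simple groups by conjugates. \emph{J. Algebra} 268 (2003), 519--571.
\bibitem{gt} R.~Guralnick and J.~Thompson. Finite groups of genus zero. \emph{J. Algebra} 131 (1990), 303--341.
\bibitem{hmx} C.~Hacon, J.~McKernan and C.~Xu. On the birational automorphisms of varieties of general type. \emph{Ann. of Math.} 177 (2013), 1077--1111.
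\bibitem{km} J.~Koll\'ar and S.~Mori. \emph{Birational Geometry of Algebraic Varieties}. Cambridge University Press, 1998.
\bibitem{ls} M.~Liebeck and J.~Saxl. Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces. \emph{Proc. London Math. Soc.} 63 (1991), 266--314.
\bibitem{nz} D.~Neftin and M.~Zieve. Monodromy groups of indecomposable coverings of bounded genus. arXiv:2403.17167.
\bibitem{neubauer} M.~Neubauer. On monodromy groups of fixed genus. \emph{J. Algebra} 153 (1992), 215--261.
\bibitem{ohtsuki} M.~Ohtsuki. A residue formula for Chern classes associated with logarithmic connections. \emph{Tokyo J. Math.} 5 (1982), 13--21.
\bibitem{prokhorov} Yu.~Prokhorov. Equivariant minimal model program. \emph{Russian Math. Surveys} 76 (2021), 461--542.
\bibitem{ritt} J.~F.~Ritt. On algebraic functions which can be expressed in terms of radicals. \emph{Trans. Amer. Math. Soc.} 24 (1922), 21--30.
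\bibitem{sakai} F.~Sakai. Weil divisors on normal surfaces. \emph{Duke Math. J.} 51 (1984), 877--887.
\bibitem{totaro} B.~Totaro. The topology of smooth divisors and the arithmetic of abelian varieties. \emph{Michigan Math. J.} 48 (2000), 611--624.
\bibitem{zariski} O.~Zariski. Sopra una classe di equazioni algebriche contenenti linearmente un parametro e risolubili per radicali. \emph{Rend. Circ. Mat. Palermo} 50 (1926), 196--218.
\end{thebibliography}

\end{document}
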